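\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\title{On finite embedding problems with solvable kernels over Hilbertian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a Hilbertian field which is algebraic over $\Qq$, possibly of infinite degree. We prove that every finite split embedding problem over $k$ with solvable kernel has a solution, in which finitely many prescribed valuations split totally. Over Hilbertian fields of any transcendence degree, we treat a class of abelian-by-nilpotent kernels containing all abelian kernels. This extends a theorem of Legrand. In particular, Shafarevich's theorem on solvable groups holds over every Hilbertian subfield of $\Qb$, and every finite $p$-group is a Galois group over every Hilbertian field containing the $2p$-th roots of unity.
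\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Embedding problems refine the inverse Galois problem by prescribing part of the extension to be built. A \emph{finite embedding problem} over a field $k$ consists of a finite Galois extension $L/k$ and a surjection of finite groups $\alpha:G\to\Gal(L/k)$. It is \emph{split} if $\alpha$ has a section. A \emph{solution} consists of a Galois extension $F/k$ containing $L$ and an isomorphism $\Gal(F/k)\to G$ which identifies $\alpha$ with restriction to $L$. D\`ebes and Deschamps \cite{DD97} predict the following.

\begin{conjecture}\label{conj}
Over a Hilbertian field, all finite split embedding problems have solutions.
\end{conjecture}

For abelian kernels, this goes back to Ikeda (see \cite[Proposition 16.4.5]{FJ08}). Legrand \cite[Theorem 1.1]{Leg21} added local conditions. Writing $k_v^h$ for the Henselization of $k$ at a valuation $v$, his theorem reads:

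\smallskip
\noindent
($*$) \emph{If $k$ is Hilbertian, $\cS$ is a finite set of Krull valuations of $k$, and $\alpha$ is split with abelian kernel, then some solution satisfies $F\subseteq L\cdot k_v^h$ for all $v\in\cS$.}
\smallskip

Larger kernels have been reached over special Hilbertian fields. Over global fields, Shafarevich treated nilpotent kernels (see \cite[Theorem 9.6.6]{NSW08}), and Fehm and Legrand \cite{FL20} included local conditions. Over number fields, solvable kernels are covered by the recent work of Demeio \cite{Dem26}, which builds on that of Harpaz and Wittenberg \cite{HW20}. Without local conditions, solvable kernels are also classical when the absolute Galois group is projective \cite{Iwa53}, and Conjecture \ref{conj} is known for ample Hilbertian fields and for rational function fields in one variable over ample fields \cite{Pop96}.

We extend ($*$) as follows. Let $\mu_n$ denote the group of $n$-th roots of unity.

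\begin{theorem}\label{main}
Let $\alpha:G\to\Gal(L/k)$ be a finite embedding problem with a section $\alpha'$ over a Hilbertian field $k$, and let $\cS$ be a finite set of Krull valuations of $k$. Suppose that one of the following holds.
\begin{enumerate}
\item The field $k$ is algebraic over $\Qq$ and $\ker(\alpha)$ is solvable.
\item We have $\ker(\alpha)=AP$, where $A$ is an abelian normal subgroup of $G$ and $P$ is a nilpotent subgroup commuting with the image of $\alpha'$. Moreover, whenever $k$ has characteristic $0$ and the Sylow $p$-subgroup of $P$ is non-abelian, $\mu_{2p}\subseteq k$ and all $v\in\cS$ have positive residue characteristic.
\end{enumerate}
Then $\alpha$ has a solution $\Gal(F/k)\to G$ with $F\subseteq L\cdot k_v^h$ for all $v\in\cS$.
\end{theorem}

Part (1) proves the solvable case of Conjecture \ref{conj}, with local conditions, for all Hilbertian subfields of $\Qb$. No assumption is made on the action of $\Gal(L/k)$, on roots of unity, or on the local degrees of $k$. The difficulty is that a solution over a number field $K\subseteq k$ may lose its surjectivity over $k$. To overcome it, we use Hilbert's irreducibility theorem to construct abelian cocycles which survive over $k$. We then show that one of them is a \emph{sum} of cocycles which lift to the solvable kernel. Some summand must survive too. The decomposition comes from a rational point on a homogeneous space. We arrange for the Brauer--Manin obstruction to vanish, and then apply Demeio's theorem.

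Part (2) concerns Hilbertian fields of any transcendence degree. Its case $P=1$ is ($*$), which is used in the proof, and its new content lies in characteristic $0$. To our knowledge, it is open whether all $p$-groups have regular realizations over $\Qq(\mu_{2p})$. We avoid this question by proving an alternative: over any algebraic extension of $\Qq(\mu_{2p})$, a given $p$-group is a Galois group or a regular Galois group. Basten's thesis \cite{Bas11} asserts regular realizations of nilpotent groups over the field generated by \emph{all} roots of unity. We do not use it.

\subsection{Applications}

The first application is to the inverse Galois problem.

\begin{corollary}\label{cor:igp}
{\rm(1)} Every finite solvable group is a Galois group over every Hilbertian field which is algebraic over $\Qq$.

\noindent
{\rm(2)} Let $G$ be a finite abelian-by-nilpotent group, for instance a $p$-group. Then $G$ is a Galois group over every Hilbertian field which contains $\mu_{2p}$ for all primes $p$ dividing $|G|$.
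\end{corollary}

The second one is to division rings. An extension of division rings is \emph{Galois} when the smaller ring is the fixed ring of the automorphism group of the extension. For Hamilton's quaternions over a number field, the next result is \cite[Theorem 1.3]{FL20}.

\begin{corollary}\label{cor:div}
Let $\mathcal{D}$ be a division ring of finite dimension over its center $k$. If $k$ is Hilbertian and algebraic over $\Qq$, then every finite solvable group is a Galois group over $\mathcal{D}$.
\end{corollary}

\section{Preliminaries}

\subsection{Places and cocycles}

Let $G_k$ be the absolute Galois group of a field $k$. Valuations are non-trivial, and homomorphisms and cochains on profinite groups are continuous. For a valuation $v$ of $k$, let $D_v\subseteq G_k$ be a decomposition group, with fixed field $k_v^h$. If $k\subseteq\Qb$, we use the same notation for archimedean places.

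A \emph{finite $k$-group} is a finite group $N$ with an action of $G_k$. A \emph{cocycle} is a map $y:G_k\to N$ with $y(\sigma\tau)=y(\sigma)\,{}^\sigma y(\tau)$. It is \emph{trivial at $v$} if there is $n\in N$ with $y(\sigma)=n^{-1}\,{}^\sigma n$ for all $\sigma\in D_v$. This does not depend on the choice of $D_v$.

For every $k\subseteq\Qb$, the map
\begin{equation}\label{abhn}
\Br(k)\to\prod_v\Br(k_v^h),
\end{equation}
where $v$ runs over all places, is injective. Indeed, a non-zero class comes from a number field $K\subseteq k$. For number fields $K'$ with $K\subseteq K'\subseteq k$, the sets of places of $K'$ at which the class is non-zero are finite and non-empty, by the Albert--Brauer--Hasse--Noether theorem. Any element of their inverse limit is a place of $k$ at which the class is non-zero.

\subsection{Specializations}\label{ssec:spec}

Let $k$ be Hilbertian and let $\cS$ be a finite set of valuations of $k$. Every separable Hilbert subset of a finite separable extension of $k$ contains elements $t\in k$ with $v(t)$ arbitrarily large for all $v\in\cS$ (see \cite[Corollary 12.2.3]{FJ08} and \cite[Proposition 19.6]{Jar91}). The following consequence is a special case of \cite[Lemma 3.10]{Leg21}.

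\begin{lemma}\label{spec}
If $E/k(T)$ is a finite Galois extension with $E\subseteq k((T))$, then there is a Galois extension $F/k$ with the same group such that $F\subseteq k_v^h$ for all $v\in\cS$.
\end{lemma}

\begin{proof}
Choose a primitive element of $E$, integral over $k[T]$, whose minimal polynomial $Q(T,Y)$ is such that $Q(0,Y)$ has distinct roots. These roots lie in $k$. By Hensel's lemma, $Q(t,Y)$ splits over $k_v^h$ when $v(t)$ is large. Now choose $t$ with all $v(t)$ large and $Q(t,Y)$ irreducible and separable.
\end{proof}

\subsection{Homogeneous spaces}\label{ssec:hom}

Let $K$ be a number field. Let $\theta:R\to V$ be an equivariant surjection of finite $K$-groups with kernel $H$, and let $z:G_K\to V$ be a cocycle. Embed $R$ in some $\SL_n$ over $K$. The fundamental group of $\SL_n/R$ is $R\rtimes G_K$, and its open subgroup
\[
\cH=\{(x,\sigma):\theta(x)=z(\sigma)\}
\]
is an extension of $G_K$ by $H$. The corresponding cover $X_z$ of $\SL_n/R$ is a homogeneous space of $\SL_n$ with geometric stabilizer $H$. We use two standard facts (see \cite{PS22,LA19}).

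\begin{itemize}
\item The $\SL_n(K)$-orbits in $X_z(K)$ correspond to the $H$-conjugacy classes of sections of $\cH\to G_K$. A section is the same as a cocycle $y:G_K\to R$ with $\theta y=z$. The same holds over every completion $K_w$, and there the orbits are open.
\item We have $\Br(X_z)=H^2(\cH,\Qb^*)$, and evaluation at a point is pullback along its section. This follows from the Hochschild--Serre spectral sequence, since $\SL_{n,\Qb}$ has only constant units and has trivial Picard and Brauer groups.
\end{itemize}

Let $\Br_{\rm nr}$ denote the unramified Brauer group.

\begin{theorem}[{\cite[Theorem 1.1]{Dem26}}]\label{demeio}
Let $X$ be a homogeneous space of $\SL_n$ over a number field $K$, with finite solvable geometric stabilizers. Then $X(K)$ is dense in the set of all $(x_w)\in\prod_wX(K_w)$ such that $\sum_w\inv_w\beta(x_w)=0$ for every $\beta\in\Br_{\rm nr}(X)$.
\end{theorem}

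For Theorem \ref{main}(2), we only need the case $X=\SL_n/P$ with $P$ a constant $p$-group. That case is contained in \cite[Th\'eor\`eme B]{HW20}.

\subsection{Functions on subsets}\label{ssec:ramsey}

If $I\mapsto f_I$ maps the subsets of a finite set to an abelian group, put $\Delta_Jf=\sum_{I\subseteq J}(-1)^{|J\setminus I|}f_I$. M\"obius inversion gives
\begin{equation}\label{mobius}
f_I=\sum_{J\subseteq I}\Delta_Jf.
\end{equation}

We use Ramsey's theorem in the following form. Given integers $d,q$ and a finite set of colors, there is an $r$ such that, for every coloring of the subsets of $\{1,\dots,r\}$ of size at most $d$, there is a \emph{homogeneous} set of size $q$. This means that the colors of its subsets depend only on their sizes.

Finally, for a finite $p$-group $P$, the augmentation ideal of $(\Zz/p^j\Zz)[P]$ is nilpotent. For $j=1$, its $|P|$-th power is zero.

\section{Proof of Theorem \ref{main}(1)}\label{sec:one}

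In this section, $k\subseteq\Qb$ is Hilbertian, $\cS$ is a finite set of valuations of $k$, and $\cS^+$ is the union of $\cS$ and the set of all archimedean places of $k$. We prove a slightly stronger statement.

\begin{theorem}\label{weak}
Let $\alpha:G\to\Gal(L/k)$ be a finite embedding problem with solvable kernel, and let $\gamma:G_k\to G$ be a homomorphism lifting the restriction map. Then there is a surjective such homomorphism whose restriction to $D_v$ is $\ker(\alpha)$-conjugate to $\gamma|_{D_v}$ for every $v\in\cS^+$.
\end{theorem}

To deduce Theorem \ref{main}(1), take for $\gamma$ the restriction map followed by $\alpha'$. The resulting surjection kills $D_v\cap G_L$. Hence the fixed field $F$ of its kernel lies in $L\cdot k_v^h$ for all $v\in\cS^+$.

\subsection{Reduction to one chief factor}

\begin{proposition}\label{key}
Let $N$ be a finite solvable $k$-group and $\theta_0:N\to V$ an equivariant surjection onto a simple $\Ff_p[G_k]$-module. Let $L'/k$ be a finite Galois extension such that $G_{L'}$ acts trivially on $N$. Then there is a cocycle $y:G_k\to N$, trivial at all $v\in\cS^+$, with $\theta_0y(G_{L'})=V$.
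\end{proposition}

\begin{proof}[Proof of Theorem \ref{weak}, assuming Proposition \ref{key}]
Choose normal subgroups $\ker(\alpha)=N_0\supset\dots\supset N_l=1$ of $G$ whose successive quotients are chief factors of $G$. Starting from $\gamma_0=\gamma$, we construct lifts $\gamma_i$ which are surjective modulo $N_i$ and satisfy the local conditions.

Given $\gamma_i$ with $i<l$, let $G_k$ act on $N_i$ by conjugation through $\gamma_i$. Since $\gamma_i$ is onto $G/N_i$, the module $V=N_i/N_{i+1}$ is simple. Apply Proposition \ref{key} to $N_i\to V$, with $G_{L'}=\ker(\gamma_i)$, and put $\gamma_{i+1}(\sigma)=y(\sigma)\gamma_i(\sigma)$. This is a homomorphism which agrees with $\gamma_i$ modulo $N_i$ and maps $G_{L'}$ onto $V$. It is therefore surjective modulo $N_{i+1}$. If $y(\sigma)=n^{-1}\,{}^\sigma n$ on $D_v$, then $\gamma_{i+1}=n^{-1}\gamma_in$ on $D_v$. So $\gamma_l$ is as required.
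\end{proof}

The rest of the section proves Proposition \ref{key}. Choose a basis $x_1,\dots,x_d$ of $V$, and lifts $g_1,\dots,g_d\in N$ of $p$-power order. Set
\[
R=N^d,\qquad \theta(n_1,\dots,n_d)=\sum_j\theta_0(n_j),\qquad H=\ker(\theta),\qquad C=\langle g_1\rangle\times\dots\times\langle g_d\rangle.
\]
The gain in passing from $N$ to $R$ is that the \emph{abelian} $p$-subgroup $C$ maps onto $V$. It need not be stable under $G_k$.

Let $m=2|R|^2$. Choose a finite Galois extension $M/\Qq$ with $\mu_{m^2}\subseteq M$ and $L'\subseteq Mk$. Put $K_0=M\cap k$ and $\Gamma=\Gal(M/K_0)$. For every field $K$ between $K_0$ and $k$, we have $\Gal(MK/K)=\Gamma$. Thus $N$, $R$ and $V$ are $K$-groups through $\Gamma$. Finally, put $\widetilde R=R\rtimes\Gamma$ and $\widetilde V=V\rtimes\Gamma$.

\subsection{Cocycles which survive over $k$}

We start from the construction behind Ikeda's theorem, arranged so as to control every place.

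\begin{lemma}\label{adm}
For every $r\geq1$, there are a number field $K$ with $K_0\subseteq K\subseteq k$ and cocycles $z_1,\dots,z_r:G_K\to V$ such that $(z_1,\dots,z_r)$ maps $G_{Mk}$ onto $V^r$, and every place $w$ of $K$ satisfies at least one of the following:
\begin{enumerate}
\item[(a)] all $z_i$ are trivial at $w$;
\item[(b)] $w$ is finite and unramified in $MK$, and all $z_i$ vanish on its inertia group;
\item[(c)] $w$ splits totally in $MK$.
\end{enumerate}
Moreover, {\rm(a)} holds at all places below $\cS^+$.
\end{lemma}

\begin{proof}
Let $\xi$ be an algebraic integer generating $M$ over $K_0$. Let $\delta$ be a positive integer divisible by $p$ and by all $\sigma\xi-\tau\xi$ with $\sigma\neq\tau$ in $\Gamma$. For $\sigma\in\Gamma$, set
\[
a_\sigma(T)=1+\frac{\delta^4}{T-\sigma\xi}=\frac{T+\delta^4-\sigma\xi}{T-\sigma\xi}.
\]
Comparing traces to $K_0$ shows that no zero of one of these functions is a pole of another. So they are independent modulo $p$-th powers in $\Qb(T)^*$. Apply \S\ref{ssec:spec} $r$ times to the variable $1/T$, each time adjoining to $Mk$ the $p$-th roots of the values already chosen. We get $t_1,\dots,t_r\in k$ such that the $r|\Gamma|$ elements $a_\sigma(t_i)$ are independent modulo $p$-th powers in $(Mk)^*$, and $|t_i|_v>|p|_v^{-2}$ for all $v\in\cS$.

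Put $K=K_0(t_1,\dots,t_r)$. Identify $\mu_p$ with $\Ff_p$ over $M$, and let $\chi_{i,\sigma}:G_{MK}\to\Ff_p$ be the Kummer character of $a_\sigma(t_i)$. Let $z_i$ represent the corestriction to $K$ of $\chi_{i,1}x_1\in H^1(MK,V)$. Then
\begin{equation}\label{res}
z_i|_{G_{MK}}=\sum_{\sigma\in\Gamma}\epsilon_\sigma\,\chi_{i,\sigma}\cdot\sigma x_1
\end{equation}
for some $\epsilon_\sigma\in\Ff_p^*$. The $\sigma x_1$ span the simple module $V$, and the $\chi_{i,\sigma}$ are independent on $G_{Mk}$. This gives the surjectivity.

Fix a place $w$ of $K$ and a place $W$ of $MK$ above it, with absolute value $|\cdot|$. By the double coset formula, (a) holds if all $a_\sigma(t_i)$ are $p$-th powers in $(MK)_W$. This is the case if $w$ is archimedean, since $M$ is totally imaginary. If $w$ is finite, Hensel's lemma shows that it is the case as soon as
\begin{equation}\label{hensel}
|a_\sigma(t_i)-1|<|p|^2\quad\text{for all }i,\sigma.
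\end{equation}
Our choice of the $t_i$ ensures \eqref{hensel} at the places below $\cS$.

Now suppose that $w$ is finite and that (c) fails. Pick $\tau\neq1$ in the decomposition group of $W$ in $\Gamma$. For all $u\in K$ and $\sigma\in\Gamma$, we have $|u-\sigma\xi|=|u-\tau\sigma\xi|$, whence
\[
|u-\sigma\xi|\geq|\sigma\xi-\tau\sigma\xi|\geq|\delta|.
\]
If $|\delta|<1$, then $|a_\sigma(t_i)-1|\leq|\delta|^3<|p|^2$, and (a) holds. If $|\delta|=1$, then $w$ is prime to $p$ and unramified in $MK$. In that case, $t_i-\sigma\xi$ and $t_i+\delta^4-\sigma\xi$ both have absolute value at least $1$ and differ by a unit. So their quotient $a_\sigma(t_i)$ is a unit, and (b) follows from \eqref{res}.
\end{proof}

The integer $r$ will be chosen in Lemma \ref{kill}. Assign type (a) to the places of $K$ below $\cS^+$, and type (b) to all other places satisfying (b). Assign to each of the finitely many remaining places a type that it satisfies.

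For $I\subseteq\{1,\dots,r\}$, let $z_I=\sum_{i\in I}z_i$, and let $\zeta_I:G_K\to\widetilde V$ be the associated homomorphism. Let $s:G_K\to\Gamma\subseteq\widetilde R$ be the restriction map. We lift $\zeta_I|_{D_w}$ to a homomorphism $s_{I,w}:D_w\to\widetilde R$, according to the type of $w$.
\begin{enumerate}
\item[(a)] Choose $n_i\in C$ with $z_i(\sigma)=\sigma\theta(n_i)-\theta(n_i)$ on $D_w$. Put $n_I=\prod_{i\in I}n_i$ and $s_{I,w}=n_I^{-1}sn_I$.
\item[(b)] The map $\zeta_I|_{D_w}$ factors through the unramified quotient $\widehat\Zz$. Let $s_{I,w}$ be any lift factoring through $\widehat\Zz$, with $s_{\emptyset,w}=s|_{D_w}$.
\item[(c)] Each $z_i|_{D_w}$ is a homomorphism to $V$. As $\mu_m\subseteq K_w$, Kummer theory lifts it to a homomorphism $\psi_i:D_w\to C$. Put $s_{I,w}=\prod_{i\in I}\psi_i$.
\end{enumerate}

\subsection{Killing the global obstruction}

We write cochains with values in $\mu_m$ additively. Let $\cB$ be the group of $2$-cochains $b:\widetilde R^2\to\mu_m$ whose coboundary $db$ is inflated from a cochain $\kappa_b$ on $\widetilde V$. Then $\kappa_b$ is a $3$-cocycle. The group $\cB$ is finite, and it depends neither on $r$ nor on $K$.

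Let $b\in\cB$. The cocycle $\zeta_I^*\kappa_b$ restricts to the coboundary of $s_{I,w}^*b$ on every $D_w$. Since $H^3(K,\mu_m)$ injects into the product of its real localizations \cite[Theorem 8.6.10]{NSW08}, there is a $2$-cochain $e_I$ on $G_K$ with $de_I=\zeta_I^*\kappa_b$. Define
\[
f_I(b)=\sum_w\inv_w\big(s_{I,w}^*b-e_I|_{D_w}\big)\in\Qq/\Zz.
\]
Almost all terms are inflated from $H^2(\widehat\Zz,\mu_m)=0$, so the sum is finite. By the reciprocity law, it does not depend on $e_I$. It follows that $f_I\in\Hom(\cB,\Qq/\Zz)$.

These invariants are of the kind introduced by Kim \cite{Kim15}. The next lemma is modeled on Shafarevich's shrinking procedure (see \cite[\S9.6]{NSW08}). Iterated differences of Brauer--Manin pairings also appear in \cite{Dem26}.

\begin{lemma}\label{kill}
If $r$ is large enough in terms of $\widetilde R$, $\widetilde V$ and $\mu_m$, then $f_I=0$ for some non-empty $I\subseteq\{1,\dots,r\}$.
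\end{lemma}

\begin{proof}
Taking $e_\emptyset=s^*b$ shows that $f_\emptyset=0$. Write $m=p^jm'$ with $p\nmid m'$. Every element of $\cB$ is the sum of one with values in $\mu_{m'}$ and one with values in $\mu_{p^j}$.

First let $b$ take values in $\mu_{m'}$. We claim that $f_I(b)=0$ for all $I$. Adding to $b$ a cochain inflated from $\widetilde V$ does not change $f_I(b)$. As $V$ is a $p$-group, the inflation $H^3(\Gamma,\mu_{m'})\to H^3(\widetilde V,\mu_{m'})$ is bijective. So we may assume that $\kappa_b$ is inflated from $\Gamma$. After subtracting the inflation of $b|_\Gamma$, we may then assume that $b$ is a cocycle vanishing on $\Gamma$, and take $e_I=0$. According to the type of $w$, the map $s_{I,w}$ is conjugate to a map into $\Gamma$, or factors through $\widehat\Zz$, or takes values in the $p$-group $C$. In each case $s_{I,w}^*b$ is a coboundary, which proves the claim.

Next let $b$ take values in $\mu_{p^j}$. Choose $d_0$ such that the $d_0$-th power of the augmentation ideal of $(\Zz/p^j\Zz)[C^3]$ vanishes, and let $|J|\geq d_0$. If $Q$ is a quotient of $C^3$, if $(h_i)_{i\in J}$ is a family in $Q$, and if $\varphi:Q\to\mu_{p^j}$ is any function, then
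\begin{equation}\label{poly}
\sum_{I\subseteq J}(-1)^{|J\setminus I|}\varphi\Big(\prod_{i\in I}h_i\Big)=0.
\end{equation}
Indeed, this is the linear extension of $\varphi$ evaluated at $\prod_{i\in J}(h_i-1)=0$.

Apply \eqref{poly} to the values of our cochains at fixed arguments. With $Q=V^3$, it gives $\Delta_J(\zeta_\bullet^*\kappa_b)=0$. Hence $\Delta_Je_\bullet$ is a cocycle on $G_K$, and each $\Delta_J(s_{\bullet,w}^*b)$ is a cocycle on $D_w$. With $Q=C$ and $Q=C^2$, it shows that the latter cocycle is zero for $w$ of types (a) and (c). For $w$ of type (b), this cocycle is inflated from $\widehat\Zz$, so it is a coboundary. By reciprocity,
\[
(\Delta_Jf)(b)=-\sum_w\inv_w(\Delta_Je_\bullet)=0.
\]

We have shown that the elements $\Delta_Jf$ of the finite group $\Hom(\cB,\Qq/\Zz)$ are killed by $p^j$, and that they vanish unless $0<|J|<d_0$. Let $q\geq p^jd_0$ be a power of $p$, so that $p^j$ divides $\binom qi$ for $0<i<d_0$. Color each $J$ with $|J|<d_0$ by $\Delta_Jf$. For large $r$, there is a homogeneous set $I$ of size $q$. Then \eqref{mobius} gives $f_I=0$.
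\end{proof}

\subsection{Unramified Brauer classes}

Fix $r$ and $I$ as in Lemma \ref{kill}. Let $X=X_{z_I}$ and $\cH$ be as in \S\ref{ssec:hom}. We have $\cH=\widetilde R\times_{\widetilde V}G_K$. By Lemma \ref{adm}, $\zeta_I$ is surjective. Let $G_\Omega$ be its kernel, so that $M\subseteq\Omega$. Then $\cH\to\widetilde R$ is surjective with kernel $G_\Omega$, and $\cH$ contains $H\times G_\Omega$.

\begin{lemma}\label{brauer}
Modulo $\Br(K)$, every $\beta\in\Br_{\rm nr}(X)$ is represented by a cocycle $b-e$ on $\cH$, where $b\in\cB$ and $e:G_K^2\to\mu_m$ satisfies $de=\zeta_I^*\kappa_b$.
\end{lemma}

\begin{proof}
We proceed in three steps.

(i) The Hochschild--Serre spectral sequence for $H\subseteq\cH$ shows that $|H|^2\beta$ comes from $\Br(K)$. So $m\beta$ comes from $2\Br(K)$, which is a divisible group. After subtracting a constant class, we may assume that $m\beta=0$. Then $\beta$ comes from some $\beta'\in H^2(\cH,\mu_m)$, which defines an extension
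\[
1\to\mu_m\to\mathcal{E}\to\cH\to1.
\]

(ii) We claim that the preimages of $H$ and $G_\Omega$ in $\mathcal{E}$ commute. Let $h\in H$. The subgroup $\cH'=\langle h\rangle\times G_\Omega$ corresponds to the cover $\SL_{n,\Omega}/\langle h\rangle$ of $X$. Since $\mu_m\subseteq\Omega$, this variety is stably rational, by Fischer's theorem and the no-name lemma. As $\beta$ is unramified, $\beta|_{\cH'}$ is therefore inflated from $G_\Omega$.

Consequently, the difference between $\beta'|_{\cH'}$ and the inflation of $\beta'|_{G_\Omega}$ vanishes in $H^2(\cH',\Qb^*)$. It is thus the Kummer boundary of an element of $H^1(\cH',\Qb^*)$, and this group equals $\Hom(\langle h\rangle,\mu_m)$ by Hilbert's Theorem 90. Since $\mu_{m^2}\subseteq\Omega$, such a boundary is inflated from $\langle h\rangle$. So $\beta'|_{\cH'}$ is a sum of classes inflated from the two factors, which proves the claim.

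(iii) Choose a lift $\widehat\nu\in\widetilde R$ of each $\nu\in\widetilde V$, and a lift $[h]\in\mathcal{E}$ of each $h\in H$. For $\sigma\in G_K$ and $\nu=\zeta_I(\sigma)$, choose a lift $[\sigma]\in\mathcal{E}$ of $(\widehat\nu,\sigma)$, continuously in $\sigma$. Every element of $\cH$ is uniquely of the form $(h\widehat\nu,\sigma)$, and we lift it to $[h][\sigma]$.

Given two such elements, put $h_0=\widehat{\nu_1}\,\widehat{\nu_2}\,(\widehat{\nu_1\nu_2})^{-1}\in H$. Define $e(\sigma_1,\sigma_2)\in\mu_m$ by $[\sigma_1][\sigma_2]=e(\sigma_1,\sigma_2)^{-1}[h_0][\sigma_1\sigma_2]$. Then
\[
[h_1][\sigma_1][h_2][\sigma_2]=e(\sigma_1,\sigma_2)^{-1}\cdot\Big([h_1]\,[\sigma_1][h_2][\sigma_1]^{-1}\,[h_0]\Big)\cdot[\sigma_1\sigma_2].
\]
The middle factor lies over $H$. By (ii), it depends only on $h_1,h_2,\nu_1,\nu_2$. So the factor set of $\mathcal{E}$ has the form $b-e$, with $b$ a cochain on $\widetilde R$. The cocycle relation says that $db=de$ on $\cH^3$. In particular, $db$ is invariant under translating its arguments by $H$. Hence $b\in\cB$ and $de=\zeta_I^*\kappa_b$.
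\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $x_w\in X(K_w)$ be a point corresponding to $s_{I,w}$. For $\beta\in\Br_{\rm nr}(X)$ and $b$ as in Lemma \ref{brauer}, we have
\[
\sum_w\inv_w\beta(x_w)=f_I(b)=0.
\]
As $H$ is solvable, Theorem \ref{demeio} provides a point of $X(K)$ in the orbit of $x_w$ for each of the finitely many $w$ below $\cS^+$. These places have type (a). We thus get a cocycle $(y_1,\dots,y_d):G_K\to N^d$ which is trivial at them and satisfies
\[
\theta_0y_1+\dots+\theta_0y_d=z_I.
\]
Since $I\neq\emptyset$, Lemma \ref{adm} shows that $z_I$ is non-zero on $G_{Mk}\subseteq G_{L'}$. So some $\theta_0y_j$ is non-zero on $G_{L'}$. Its restriction to $G_{L'}$ is a $G_k$-equivariant homomorphism to the simple module $V$, hence is surjective. The cocycle $y=y_j|_{G_k}$ has the required properties. \qed

\section{Proof of Theorem \ref{main}(2)}

\subsection{Regular realizations of $p$-groups}

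Ramsey theory was applied to fields with finitely generated absolute Galois group by Im and Larsen \cite{IL13}. Here we apply it to the Galois action on a fundamental group.

\begin{lemma}\label{regular}
Let $k_0\subseteq\Qb$ contain $\mu_p$, and let $\mathcal{G}$ be the maximal pro-$p$ quotient of $G_{k_0}$. Suppose that there is a topologically finitely generated closed subgroup $\Lambda$ of $G_\Qq$ such that $\Lambda\cap G_{k_0}$ maps onto $\mathcal{G}$. Then every finite $p$-group $P$ is the group of a Galois extension $E/k_0(T)$ with $E\subseteq k_0((T))$.
\end{lemma}

\begin{proof}
We may assume that $q=|P|>1$. Let $\zeta$ be a primitive $q$-th root of unity, and let $r$ be a large integer. The points
\[
\xi_{i,a}=3i+\zeta^a\qquad(1\leq i\leq r,\ a\in(\Zz/q\Zz)^*)
\]
are distinct and non-zero. Let $\Theta\subseteq\Qb((T))$ be the maximal pro-$p$ extension of $\Qb(T)$ unramified outside these points and $\infty$, and put $\Pi=\Gal(\Theta/\Qb(T))$. Letting $G_\Qq$ act on coefficients, we have $\Gal(\Theta/\Qq(T))=\Pi\rtimes G_\Qq$.

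Choose an inertia generator $x_{i,a}\in\Pi$ above each $\xi_{i,a}$, all normalized by the same compatible system of roots of unity. By Riemann's existence theorem, $\Pi$ is a free pro-$p$ group. The $x_{i,a}$ form a basis of its Frattini quotient, hence of $\Pi$. Let $\gamma_1,\dots,\gamma_n$ generate $\Lambda$, and let $\chi$ be the $p$-adic cyclotomic character. The branch cycle argument gives elements $c_{l,i,a}\in\Pi$ with
\[
\gamma_l\,x_{i,a}\,\gamma_l^{-1}=c_{l,i,a}\;x_{i,\chi(\gamma_l)a}^{\chi(\gamma_l)}\;c_{l,i,a}^{-1}.
\]
For a map $\lambda:\{1,\dots,r\}\to P$, define $\rho_\lambda:\Pi\to P$ by $\rho_\lambda(x_{i,a})=\lambda(i)^{1/a}$. By the last formula, $\rho_\lambda$ is $\Lambda$-invariant provided that
\begin{equation}\label{commute}
\rho_\lambda(c_{l,i,a})\text{ commutes with }\lambda(i)\quad\text{for all }l,i,a.
\end{equation}

Color each subset $\{i_1<\dots<i_t\}$ with $t\leq q$ by the table of all $\rho_\lambda(c_{l,i_j,a})$, where $\lambda$ is trivial outside the subset. This table is indexed by $l$, $j$, $a$ and $(\lambda(i_1),\dots,\lambda(i_t))\in P^t$. So the number of colors is bounded independently of $r$, and for large $r$ there is a homogeneous set $B$ of size $q^2$. Cut $B$ into consecutive blocks $B_g$ ($g\in P$) of size $q$. Let $\lambda$ be equal to $g$ on $B_g$ and to $1$ outside $B$. Then $\rho_\lambda$ is surjective.

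We check \eqref{commute}. It is clear for $i\notin B$, so let $i\in B_g$ and $c=c_{l,i,a}$. For $I\subseteq B$, let $\lambda_I$ agree with $\lambda$ on $I$ and be trivial elsewhere, and put $f_I=\rho_{\lambda_I}(c)\in\Ff_p[P]$. To compute these finitely many elements, we may replace $c$ by a finite word in the basis. Thus there are elements $h_t\in P$ and indices $j_t$, independent of $I$, such that
\[
f_I=\prod_t\big(1+\mathbf{1}_I(j_t)(h_t-1)\big).
\]
Expanding this ordered product shows that $\Delta_Jf$ lies in the $|J|$-th power of the augmentation ideal. Hence $\Delta_Jf=0$ for $|J|\geq q$.

For $|J|<q$, the element $\Delta_Jf$ can be read from the color of $J\cup\{i\}$. By homogeneity, it depends only on $J\cap B_g$ and on the numbers $|J\cap B_h|$ for $h\neq g$. The number of sets with the same data as $J$ is
\[
\prod_{h\neq g}\binom{q}{|J\cap B_h|},
\]
which is divisible by $p$ unless $J\subseteq B_g$. So \eqref{mobius} yields $\rho_\lambda(c)=f_B=f_{B_g}\in\langle g\rangle$. This proves \eqref{commute}.

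Finally, $k_0(\zeta)/k_0$ is a $p$-extension, and $G_{k_0(\zeta)}$ acts trivially on the Frattini quotient of $\Pi$. The automorphisms of $\Pi$ with the latter property form a pro-$p$ group. So $G_{k_0}$ acts on $\Pi$ through $\mathcal{G}$, and $\rho_\lambda$ is $G_{k_0}$-invariant. It therefore extends to a surjection $\Pi\rtimes G_{k_0}\to P$ which is trivial on $G_{k_0}$. Take for $E$ the fixed field of its kernel.
\end{proof}

\subsection{An alternative for algebraic fields}

\begin{proposition}\label{alt}
Let $k_0\subseteq\Qb$ contain $\mu_{2p}$, let $\cS_0$ be a finite set of valuations of $k_0$, and let $P$ be a finite $p$-group. Then at least one of the following holds:
\begin{enumerate}
\item[(A)] there is a surjection $G_{k_0}\to P$ which kills $D_v$ for all $v\in\cS_0$;
\item[(B)] there is a Galois extension $E/k_0(T)$ of group $P$ with $E\subseteq k_0((T))$.
\end{enumerate}
\end{proposition}

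\begin{proof}
Let $\Sigma$ be the set of valuations of $k_0$ whose local degree over $\Qq$ is not divisible by $p^\infty$.

\emph{Suppose that $\Sigma$ is infinite.} Choose distinct $v_g\in\Sigma\setminus\cS_0$ for $g\in P$. Take a number field $K$ with $\mu_{2p}\subseteq K\subseteq k_0$, and put $w_g=v_g|_K$. If $K$ is large enough, the $v_g$ and the elements of $\cS_0$ have distinct restrictions to $K$, and $D_{v_g}$ has index prime to $p$ in $D_{w_g}$. Let $\varphi_g:D_{w_g}\to\langle g\rangle$ be an unramified surjection. On $X=\SL_n/P$ over $K$, let $x_{w_g}$ correspond to $\varphi_g$, and let $x_w$ be the base point $x_0$ at all other places.

Let $\beta\in\Br_{\rm nr}(X)$ satisfy $\beta(x_0)=0$. Then $\beta$ vanishes on $X(K_w)$ for all $w$ outside a finite set $U$, which we may assume to contain the $w_g$. Fix $g$. As $\mu_{2p}\subseteq K$, the Grunwald--Wang theorem has no special case here. It gives a character $G_K\to\langle g\rangle$ which induces $\varphi_g$ at $w_g$ and is trivial at the other places of $U$. Reciprocity at a corresponding point of $X(K)$ shows that $\beta(x_{w_g})=0$.

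Thus $(x_w)$ is orthogonal to $\Br_{\rm nr}(X)$. By Theorem \ref{demeio}, there is a homomorphism $\rho:G_K\to P$ which is conjugate to $\varphi_g$ at each $w_g$ and trivial at the places below $\cS_0$. Since $\varphi_g(D_{v_g})=\langle g\rangle$, the subgroup $\rho(G_{k_0})$ meets every conjugacy class of $P$. So it equals $P$, and (A) holds.

\emph{Suppose that $\Sigma$ is finite.} Enlarging $\cS_0$, we may assume that $\Sigma\subseteq\cS_0$. Let $W$ be the group of characters $G_{k_0}\to\Zz/p\Zz$ which kill $D_v$ for all $v\in\cS_0$.

If $W$ is finite, then the maximal pro-$p$ quotient of $G_{k_0}$ is generated by the images of these $D_v$ and finitely many further elements. Each $D_v$ lies in a decomposition group of $G_\Qq$, and such a group is finitely generated \cite[Theorem 7.4.1]{NSW08}. So Lemma \ref{regular} gives (B).

If $W$ is infinite, there is a surjection from $G_{k_0}$ onto the Frattini quotient of $P$ which kills $D_v$ for all $v\in\cS_0$. We lift it to $P$ through successive central extensions by $\Zz/p\Zz$, keeping this local property. At each step, the obstruction lies in $H^2(k_0,\Zz/p\Zz)\cong\Br(k_0)[p]$. It vanishes at $v\in\cS_0$, where the homomorphism is trivial. Every other place is complex or has local degree divisible by $p^\infty$, so its Brauer group has no $p$-torsion. By \eqref{abhn}, a lift exists.

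The restrictions of this lift to the $D_v$ with $v\in\cS_0$ are characters with values in $\Zz/p\Zz$. By Kummer theory and weak approximation, they come from a single character of $G_{k_0}$. Dividing by it restores the local property. The homomorphism $G_{k_0}\to P$ obtained at the end is onto the Frattini quotient, hence onto $P$. So (A) holds.
\end{proof}

\subsection{End of the proof}

Assume the hypotheses of Theorem \ref{main}(2), and let $n=[L:k]$. We first realize each Sylow $p$-subgroup $Q$ of $P^n$ by a Galois extension of $k$ contained in $k_v^h$ for all $v\in\cS$.

If $Q$ is abelian, this follows from ($*$). If $k$ has characteristic $\ell>0$, we use \cite[Theorem 1.1]{FL20}: over a global field, every finite solvable group has a realization in which finitely many given primes split totally. This gives a Galois extension $E/\Ff_\ell(T)$ of group $Q$ inside $\Ff_\ell((T))$. It is regular, so Lemma \ref{spec} applies to $Ek/k(T)$ and gives the group $Q$.

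In the remaining case, $k$ has characteristic $0$, the field $k_0=k\cap\Qb$ contains $\mu_{2p}$, and the elements of $\cS$ restrict to non-trivial valuations of $k_0$. Apply Proposition \ref{alt} to these restrictions and to $Q$. In case (A), compose with the restriction map $G_k\to G_{k_0}$, which is surjective. In case (B), apply Lemma \ref{spec} to $Ek/k(T)$.

Taking the compositum over all $p$, we obtain $n$ linearly disjoint Galois extensions of $k$ of group $P$, each contained in all $k_v^h$. Their intersections with $L$ are linearly disjoint, and $2^n>[L:k]$. So one of them, say $F_1$, satisfies $F_1\cap L=k$. Then $\Gal(LF_1/k)=P\times\Gal(L/k)$.

This group acts on $A$ by conjugation in $G$, through $\alpha'$ on the second factor. Apply ($*$) to the split embedding problem
\[
A\rtimes(P\times\Gal(L/k))\to\Gal(LF_1/k).
\]
We get a solution field $F_2$ with $F_2\subseteq LF_1\cdot k_v^h=L\cdot k_v^h$ for all $v\in\cS$. The map $(a,x,\sigma)\mapsto ax\alpha'(\sigma)$ is a surjection onto $G$, compatible with the maps to $\Gal(L/k)$. The subfield of $F_2$ fixed by its kernel is the required solution to $\alpha$. \qed

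\section{Proofs of the applications}

\subsection{Proof of Corollary \ref{cor:igp}}

Part (1) is Theorem \ref{main}(1) with $L=k$. For (2), let $A$ be an abelian normal subgroup of $G$ with $G/A$ nilpotent, and let $P$ be a minimal subgroup with $G=AP$. By minimality, $A\cap P$ lies in the Frattini subgroup of $P$. So $P$ is nilpotent, and Theorem \ref{main}(2) applies with $L=k$ and $\cS=\emptyset$. \qed

\subsection{Proof of Corollary \ref{cor:div}}

Let $n^2=\dim_k\mathcal{D}$. Every model of $\mathcal{D}$ over a number field is a division algebra, so it has exponent $n$. Hence $[\mathcal{D}]$ has order $n$ in $\Br(k)$. By \eqref{abhn}, for each $0<j<n$ there is a place $v_j$ at which $j[\mathcal{D}]$ is non-zero.

Given a finite solvable group $G$, Theorem \ref{weak} provides a Galois extension $F/k$ of group $G$ contained in all $k_{v_j}^h$. Then $\mathcal{D}\otimes_kF$ has exponent $n$, so it is a division ring. Its automorphisms over $\mathcal{D}$ preserve the center $F$. They therefore form the group $\Gal(F/k)$, whose fixed ring is $\mathcal{D}$. \qed

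\section{Concluding remarks}

\noindent
(1) The statement one would like is ($*$) for all solvable kernels over all Hilbertian fields. We neither prove nor disprove it. Applied to the $T$-adic valuation of $\Qq(T)$, it would make every finite solvable group a regular Galois group over $\Qq$.

The two arithmetic hypotheses in Theorem \ref{main}(2) are tied to the same problem. Dropping the one on residue characteristics would give regular realizations of all $p$-groups over $\Qq(\mu_{2p})$. Dropping the one on roots of unity, even for $\cS=\emptyset$, would give regular realizations of all $p$-groups over the maximal $p$-extension $k_0$ of $\Qq$, because every Galois $p$-extension of $k_0(T)$ is regular.

\smallskip
\noindent
(2) If $k_0\subseteq\Qb$ and $G_{k_0}$ is finitely generated, we may take $\Lambda=G_{k_0}$ in the proof of Lemma \ref{regular}, and no root of unity is needed. So every finite nilpotent group is a regular Galois group over the fixed field of any finitely many elements of $G_\Qq$. This agrees with the conjecture of Junker and Koenigsmann \cite{JK10} that such fields are ample.

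\end{document}
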